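\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator*{\av}{av}
\newcommand{\EI}{\mathbf E}\newcommand{\RI}{\mathbf R}\newcommand{\ZI}{\mathbf Z}
\newcommand{\En}{\mathcal E}\newcommand{\e}{\varepsilon}

\title[Fixed points for random groups near density $1/2$]{Random groups near density $1/2$ have fixed points\\ in all CAT(0) spaces of a given dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a random group at density $d>\frac12-\frac1{36D+6}$ fixes a point whenever it acts isometrically on a complete CAT(0) space of dimension at most $D$. This holds in Gromov's model and in the triangular model, with no assumption on the action or on the singularities of the space.

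Consequently, a complete CAT(0) space on which a random group at density $d<\frac12$ acts properly has dimension at least of the order of $1/(1-2d)$, although the group is hyperbolic and has a classifying space of dimension 2.
\end{abstract}

\maketitle

\section{Introduction}

Fix integers $m\geq 2$, $\ell\geq 3$ and a real number $0<d<1$. A \emph{random group at density $d$} is given by $m$ generators and by $\lfloor (2m-1)^{d\ell}\rfloor$ relators, drawn independently and uniformly among the cyclically reduced words of length $\ell$. There are two classical regimes:
\begin{itemize}
\item in \emph{Gromov's model}, $m$ is fixed and $\ell\to\infty$;
\item in the \emph{triangular model}, $\ell=3$ and $m\to\infty$.
\end{itemize}
A property holds \emph{with high probability} if its probability tends to 1. For $d<1/2$, in either model, the group is with high probability infinite, torsion free and hyperbolic, and it has a classifying space of dimension 2 (see \cite{Gr93,Zuk,Oll}).

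Whether this coarse negative curvature comes from an action on a CAT(0) space is the generic case of a well-known problem of Gromov. At low density it does. In Gromov's model the group acts geometrically on a CAT(0) cube complex if $d<1/6$, by Ollivier and Wise \cite{OW}, and on a CAT($-1$) complex of dimension 2 if $d<1/12$, by a construction of Gromov and Brown \cite{Brown}. In the other direction, a hyperbolic group with no geometric CAT(0) action is constructed in the recent preprint \cite{OAI}. The present paper concerns the densities close to $1/2$.

\subsection{Fixed points in dimension $D$}
The \emph{dimension} of a CAT(0) space is the supremum of the covering dimensions of its compact subsets \cite{Kl}. For a polyhedral complex with finitely many shapes this is the usual dimension. All actions below are by isometries.

Random groups are known to have fixed points in CAT(0) spaces whose singularities are suitably controlled (see Section \ref{s2}). We show that, close to the critical density, a bound on the dimension is enough.

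\begin{theorem}\label{th1}
Let $D\geq 1$ be an integer and let
\[
d>\frac12-\frac1{36D+6}.
\]
In Gromov's model and in the triangular model, a random group $G$ at density $d$ has the following property with high probability: every action of $G$ on a complete CAT(0) space of dimension at most $D$ has a global fixed point.
\end{theorem}

The space is allowed to depend on $G$. It need not be locally compact or polyhedral, and the action need not be semisimple. Since an infinite group cannot act properly with a fixed point, we obtain:

\begin{corollary}\label{c2}
Let $d<1/2$. With high probability, every complete CAT(0) space on which a random group at density $d$ acts properly has dimension at least
\[
\frac1{18(1-2d)}-\frac16 .
\]
\end{corollary}

Thus no single dimension accommodates CAT(0) structures for random groups at all densities below $1/2$. We do not decide whether, for fixed $d$, there is a geometric action in some larger dimension.

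\subsection{Random triangular relations}
Both cases of Theorem \ref{th1} derive from one statement. Consider three disjoint sets $S_1,S_2,S_3$ with $n$ elements each, indexed by $\ZI/3\ZI$, and write $S$ for their union. If $R\subset S_1\times S_2\times S_3$, an \emph{$R$-action} on a space $X$ assigns an isometry of $X$ to each element of $S$, in such a way that $abc=1$ for all $(a,b,c)\in R$.

\begin{theorem}\label{th3}
Let $D\geq 1$ and $0<\e<1/(12D+2)$. Let $R$ contain each triple independently, with a common probability at least $n^{-3/2-\e}$. With high probability as $n\to\infty$, for every $R$-action on a complete CAT(0) space $X$ of dimension at most $D$, there are $x_1,x_2,x_3\in X$ such that
\[
x_i=ax_{i+1}\qquad\text{for all } i\in\ZI/3\ZI \text{ and } a\in S_i.
\]
\end{theorem}

Here is the idea of the proof. The corners of a triangle in a CAT(0) space are acute on average, but only about $\sqrt n$ generators share a corner of a relator with a given generator. Gluing a few relators produces quadrilaterals. Their corners are on average at most right angles, and they are much more numerous: for small $\e$, a typical family of $D+1$ generators has common neighbours which meet one member of the family in a triangle and all the others in quadrilaterals. This gives a way of moving the base point which suits these $D+1$ generators at once. Helly's theorem turns it into a move which decreases the total energy.

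After recalling earlier work in Section \ref{s2}, we deduce Theorem \ref{th1} from Theorem \ref{th3} in Section \ref{s3}. The geometric part of the proof of Theorem \ref{th3} is in Section \ref{s4}, and the proof is completed in Section \ref{s5}.

\section{Fixed point properties}\label{s2}

At density $d>1/3$, random groups have property (T), and so have fixed points in Hilbert spaces (\.Zuk \cite{Zuk}, Kotowski and Kotowski \cite{KK}). In Gromov's model they have fixed points in trees at every positive density, by Dahmani, Guirardel and Przytycki \cite{DGP}. Munro \cite{Mu} extended this to CAT(0) cube complexes of any given dimension, provided there are enough generators.

For general CAT(0) targets the standard method is to decrease the energy of an equivariant map. It was developed by Wang \cite{Wang}, Gromov \cite{Gr03} and Izeki--Nayatani \cite{IN}, and applied to several models of random groups in \cite{IN,IKN,NS}. These applications need a uniform Poincar\'e inequality for the target or its tangent cones, usually expressed as a bound on the Izeki--Nayatani invariant. A bound on the dimension gives no such inequality, as is shown by cones over expanders of large girth (Kondo \cite{Ko}). We follow the same energy scheme and replace the Poincar\'e inequality by Helly's theorem, in the following form.

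\begin{theorem}[see \cite{Kl,Iv}]\label{helly}
In a CAT(0) space of dimension at most $D$, a finite family of convex sets has a common point as soon as any $D+1$ or fewer of its members do.
\end{theorem}

Theorems of this kind are a classical source of fixed points, see Farb \cite{Farb} and \cite{ABJLMS}. There they are applied to the fixed sets of finite or nilpotent subgroups. Here the convex sets will be balls.

Let us fix some notation in a complete CAT(0) space $X$. For $x,y,z\in X$ put
\[
\langle y,z\rangle_x=\tfrac12\left(\dist(x,y)^2+\dist(x,z)^2-\dist(y,z)^2\right),
\]
so that $|\langle y,z\rangle_x|\leq \dist(x,y)\dist(x,z)$. We use three standard facts, for which we refer to Sturm \cite{St}.
\begin{itemize}
\item[(a)] If $q\in[x,z]$ and $\dist(x,q)=t\dist(x,z)$, then
\[
\dist(q,y)^2\leq \dist(x,y)^2-2t\langle y,z\rangle_x+t^2\dist(x,z)^2 .
\]
\item[(b)] For a closed polygon $(y_j)$, consider $\sum_j\langle y_{j-1},y_{j+1}\rangle_{y_j}$. For a triangle this is half the sum of the squares of the sides. For a quadrilateral it is the sum of the squares of the sides minus the sum of the squares of the diagonals, which is nonnegative.
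\item[(c)] If $\mu$ is a finitely supported probability measure, the function $y\mapsto\int\dist(y,z)^2d\mu(z)$ attains its minimum $\Var(\mu)$ at a unique point $\bary(\mu)$. One has $\varphi(\bary(\mu))\leq\int\varphi\,d\mu$ for continuous convex $\varphi$, and $\bary$ is 1-Lipschitz for the $L^1$ Wasserstein distance.
\end{itemize}
The symbol $\av$ denotes the uniform average over a finite set.

\section{Proof of Theorem \ref{th1}}\label{s3}

We assume Theorem \ref{th3} and cut relators into three pieces, as in \cite{Zuk,KK}. In the triangular model, let $n=m$ and let each $S_i$ be a copy of the set of generators.

In Gromov's model, fix two distinct generators $s,t$, and let $W_k$ be the set of reduced words of length $k$ which begin and end with $s$. For $k\geq3$ we have $(2m-1)^{k-3}\leq |W_k|\leq |W_{k+1}|\leq(2m-1)^{k}$. Write $\ell=\ell_1+\ell_2+\ell_3$ with $\ell_1\leq \ell_2\leq\ell_3\leq\ell_1+1$. Put $S_1=W_{\ell_1}$ and $n=|S_1|$, and let $S_2$, $S_3$ be copies of $n$-element subsets of $W_{\ell_2}$, $W_{\ell_3}$.

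In both cases the $n^3$ words $abc$, for $(a,b,c)\in S_1\times S_2\times S_3$, are distinct and cyclically reduced of length $\ell$. The number of all cyclically reduced words of length $\ell$ is of order $n^3$, and the number $N$ of relators is of order $n^{3d}$. A Poisson variable of mean $N/2$ is at most $N$ with high probability. If we stop drawing relators after that many steps, the words occur independently, with a common probability of order $n^{3d-3}$. By the assumption on $d$, this exceeds $n^{-3/2-\e}$ for some $0<\e<1/(12D+2)$ and all large $n$. Hence, with high probability, every action of $G$ on a complete CAT(0) space of dimension at most $D$ admits points $x_1,x_2,x_3$ as in Theorem \ref{th3}.

In the triangular model each generator permutes these points cyclically, so their barycenter is fixed by $G$.

In Gromov's model we may assume $\ell_1\geq5$. For $\alpha,\beta\in\{s,t\}$ put
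\[
y_\alpha=(s\alpha)^{-1}x_1,\qquad y'_\beta=\beta s^{\ell_1-4}x_2 .
\]
If $u$ is a generator or the inverse of a generator, and $u\neq\alpha^{-1},\beta^{-1}$, then the word $s\alpha u\beta s^{\ell_1-4}$ lies in $S_1$, so $y_\alpha=uy'_\beta$. The case $u=s$ shows that $y=y_\alpha$ and $y'=y'_\beta$ do not depend on $\alpha$ and $\beta$. It follows that $y=uy'$ for every $u$. So each generator exchanges $y$ and $y'$, and $G$ fixes their midpoint. \qed

\section{Compatible kernels}\label{s4}

A \emph{kernel} on a finite set $V$ is a function $B:V\times V\to\RI_+$. The next definition asks that $D+1$ typical rows of $B$ can be imitated by a single probability measure.

\begin{definition}\label{d5}
The kernel $B$ is \emph{$(D,\eta)$-compatible} if there are probability measures $\nu_{\bf a}$ on $V$, for ${\bf a}=(a_0,\ldots,a_D)\in V^{D+1}$, such that
\[
\av_{\bf a}\left|\int F(a_j,b)\,d\nu_{\bf a}(b)-\av_b B(a_j,b)F(a_j,b)\right|\leq\eta\|F\|_\infty
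\]
for all $0\leq j\leq D$ and all $F:V\times V\to\RI$.
\end{definition}

We first compare the variance of a measure with that of a sample. The proof is the stability argument of Bousquet and Elisseeff \cite{BE}.

\begin{lemma}\label{sample}
Let $\mu$ be a finitely supported probability measure on a ball of radius $M$ in a complete CAT(0) space. Let $\mu_k$ be the empirical measure of $k$ independent points of law $\mu$. Then
\[
\Var(\mu)\leq \EI\Var(\mu_k)+8M^2/k.
\]
\end{lemma}

\begin{proof}
Let $y=\bary(\mu_k)$. Replace the first sample point by a new independent point $z$ of law $\mu$, and let $y'$ be the new barycenter. By (c), both $y$ and $y'$ lie in the ball, and $\dist(y,y')\leq 2M/k$. Thus $\dist(y,z)^2\leq\dist(y',z)^2+8M^2/k$. Now $\EI\dist(y,z)^2\geq\Var(\mu)$ because $z$ is independent of $y$, and $\EI\dist(y',z)^2=\EI\Var(\mu_k)$ by symmetry.
\end{proof}

\begin{proposition}\label{p7}
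Let $B$ be a $(D,\eta)$-compatible kernel on $V$, and let $X$ be a complete CAT(0) space of dimension at most $D$. Let $z$ map $V$ into the ball of radius $M$ about a point $x\in X$, and let $\mu$ be the image of the uniform measure. Put
\[
\gamma=\av_{a,b}B(a,b)\langle z(a),z(b)\rangle_x .
\]
Then for every $t\in[0,1]$ and every integer $k\geq D+1$,
\[
\Var(\mu)\leq\av_a\dist(x,z(a))^2-2t\gamma+\left(t^2+2k^{D+1}\eta+8/k\right)M^2 .
\]
\end{proposition}

\begin{proof}
Let $F(a,b)=\langle z(a),z(b)\rangle_x$, so that $\|F\|_\infty\leq M^2$. For ${\bf a}\in V^{D+1}$, let $e({\bf a})$ be the sum over $j$ of the absolute values appearing in Definition \ref{d5}. The average of $e$ is at most $(D+1)\eta M^2$. Define
\[
r(a)=\dist(x,z(a))^2-2t\av_b B(a,b)F(a,b)+t^2M^2 .
\]
Let $q(b)$ be the point of $[x,z(b)]$ at distance $t\dist(x,z(b))$ from $x$, and let $y_{\bf a}$ be the barycenter of $q_*\nu_{\bf a}$. By (c) and (a), for each $j$ we have
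\begin{equation}\label{e1}
\dist(y_{\bf a},z(a_j))^2\leq\int\dist(q(b),z(a_j))^2\,d\nu_{\bf a}(b)\leq r(a_j)+2e({\bf a}).
\end{equation}

Choose $c_1,\ldots,c_k$ independently and uniformly in $V$. Let $e^*$ be the sum of $e$ over all subsequences of length $D+1$. Then
\[
\EI e^*\leq \binom k{D+1}(D+1)\eta M^2\leq k^{D+1}\eta M^2 .
\]
By \eqref{e1}, any $D+1$ of the $k$ convex sets
\[
\{y\in X:\ \dist(y,z(c_j))^2\leq r(c_j)+2e^*\}
\]
have a common point. By Theorem \ref{helly} they all do. So the empirical measure of the points $z(c_j)$ has variance at most $\frac1k\sum_jr(c_j)+2e^*$. It remains to take expectations and to apply Lemma \ref{sample}.
\end{proof}

\section{Proof of Theorem \ref{th3}}\label{s5}

We construct three kernels in Section \ref{51}, prove that they are compatible in Section \ref{52}, and find the points $x_i$ in Section \ref{53}. Implied constants depend only on $D$ and $\e$.

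\subsection{Discs in the octahedron}\label{51}
Consider the boundary of the octahedron, with opposite vertices $u_i,u_i'$ of \emph{colour} $i\in\ZI/3\ZI$. An edge joining the colours $i$ and $i+1$ has \emph{type} $i$, and is oriented from $i$ to $i+1$. Each face has one edge of each type.

After increasing $\e$ slightly, we may assume that $R$ contains independent random sets $R_{l,f}$, indexed by $0\leq l\leq D$ and by the eight faces $f$, each of which contains each triple independently with probability $p=n^{-3/2-\e}$. We still have
\begin{equation}\label{e2}
(6D+1)\e<1/2,\qquad\text{and in particular } \e<1/14 .
\end{equation}

We use seven discs in the octahedron:
\begin{itemize}
\item the face $T=u_1u_2u_3$;
\item the union $P_i$ of the four faces containing $u_i$;
\item the union $Q_i$ of the six faces not containing the edge $u_{i+1}u_{i+2}$.
\end{itemize}
The boundary of $P_i$ is the quadrilateral $u_{i+1}u_{i+2}u'_{i+1}u'_{i+2}$, and that of $Q_i$ is $u_iu_{i+1}u_i'u_{i+2}$. No face of $P_i$ or $Q_i$ contains two boundary edges.

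A \emph{labelling} $\lambda$ of one of these discs $Y$ assigns an element of $S_i$ to each edge of type $i$, and hence a triple $\lambda(f)$ to each face. For $0\leq l\leq D$ its weight is
\[
\omega_l(\lambda)=\prod_{f\subset Y}p^{-1}\,{\bf 1}[\lambda(f)\in R_{l,f}].
\]
A \emph{corner} of $Y$ is an ordered pair $c=(\alpha,\beta)$ of distinct boundary edges with a common vertex. Its colour is the colour of this vertex. Let $A_{c,l}(a,b)$ be the average of $\omega_l$ over the labellings with $\lambda(\alpha)=a$ and $\lambda(\beta)=b$. This random variable has expectation 1.

Put $V_i=S_i\cup S_{i-1}$. This divides $V_i\times V_i$ into four blocks, and if $c$ has colour $i$ then $A_{c,l}$ is a function on one of them. From the boundaries listed above, each block receives two corners of the discs $Q_j$, each diagonal block receives four corners of the discs $P_j$, and each off-diagonal block receives one corner of $T$. Define kernels $B_{i,l}$ on $V_i$ block by block:
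\begin{itemize}
\item for $l\geq1$, take the average of $A_{c,l}$ over the two corners of the $Q_j$;
\item for $l=0$, take the average of $A_{c,0}$ over the four corners of the $P_j$ on a diagonal block, and take $A_{c,0}$ for the corner of $T$ on an off-diagonal block.
\end{itemize}
Finally set $B_i=\frac1{D+1}\sum_lB_{i,l}$. For $a\in S$, let $\deg(a)$ be the number of triples of $R_{0,T}$ containing $a$, divided by $n^2p$.

Given an $R$-action on a complete CAT(0) space $X$ and points $x_1,x_2,x_3\in X$, put $\rho(a)=\dist(x_i,ax_{i+1})$ for $a\in S_i$. The \emph{energy} is
\[
\En=\frac1n\sum_{a\in S}\rho(a)^2 .
\]
Define $z_i:V_i\to X$ by $z_i(a)=ax_{i+1}$ on $S_i$ and $z_i(a)=a^{-1}x_{i-1}$ on $S_{i-1}$. In both cases $\dist(x_i,z_i(a))=\rho(a)$.

\begin{lemma}\label{pos}
If $\deg(a)\geq1/2$ for all $a\in S$, then
\[
\sum_i\ \av_{a,b\in V_i}B_i(a,b)\langle z_i(a),z_i(b)\rangle_{x_i}\geq\frac{\En}{8(D+1)} .
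\]
\end{lemma}

\begin{proof}
Let $\lambda$ be a labelling of a disc $Y$ with $\omega_l(\lambda)\neq0$. Since $Y$ is simply connected and its faces carry relations, there are isometries $g_v$, indexed by the vertices, such that $g_{v'}=g_v\lambda(vv')$ for every oriented edge $vv'$. Send each vertex $v$ of colour $i$ to $y_v=g_vx_i$. If $v'$ is joined to $v$ by an edge labelled $a$, with either orientation, then $y_{v'}=g_vz_i(a)$. So for a corner $(vv',vv'')$ of colour $i$ with labels $(a,b)$ we have
\[
\langle z_i(a),z_i(b)\rangle_{x_i}=\langle y_{v'},y_{v''}\rangle_{y_v}.
\]

Let $\sigma_l(Y)$ be the sum, over the corners $c$ of $Y$, of $\av_{a,b}A_{c,l}(a,b)\langle z_i(a),z_i(b)\rangle_{x_i}$, where $i$ is the colour of $c$. Each boundary vertex carries two corners. Hence $\sigma_l(Y)$ is the average over $\lambda$ of $2\omega_l(\lambda)$ times the sum in (b) for the boundary polygon. This gives
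\[
\sigma_l(P_j)\geq0,\qquad\sigma_l(Q_j)\geq0,\qquad \sigma_0(T)=\frac1n\sum_{a\in S}\deg(a)\rho(a)^2\geq\frac\En2 .
\]
If $B_i$ is replaced by $B_{i,l}$, the left side of the asserted inequality equals $\frac18\sum_j\sigma_l(Q_j)\geq0$ for $l\geq1$. For $l=0$ it equals $\frac1{16}\sum_j\sigma_0(P_j)+\frac14\sigma_0(T)\geq\En/8$. Now average over $l$.
\end{proof}

\subsection{Compatibility of the kernels $B_i$}\label{52}
In this subsection $\EI$ is the expectation over the sets $R_{l,f}$. The events we consider depend only on these sets, and not on any action.

\begin{lemma}\label{tri}
Let $A=A_{c,0}$ for a corner $c$ of $T$. The entries of $A$ are independent, and $\EI A(a,b)^2=O(n^{1/2+\e})$. With high probability, $1/2\leq\deg(a)\leq2$ for all $a\in S$, and the operator
\[
g\mapsto\av_b\,(A(\cdot,b)-1)g(b)
\]
has $\ell^2$ operator norm $O(n^{-1/4+\e/2}\sqrt{\log n})$.
\end{lemma}

\begin{proof}
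The variables $npA(a,b)$ are independent and binomial with parameters $n$ and $p$, which gives the first assertion. The variables $n^2p\deg(a)$ are binomial with mean $n^{1/2-\e}$, so Chernoff's inequality bounds all the degrees.

The matrix Bernstein inequality \cite[Theorem 1.6]{Tr} concerns independent centered $n\times n$ matrices $Z_k$ with $\|Z_k\|\leq v$, $\|\sum\EI Z_kZ_k^*\|\leq v$ and $\|\sum\EI Z_k^*Z_k\|\leq v$. It bounds the probability that $\|\sum Z_k\|\geq\tau$ by $2n\exp(-\tau^2/(2v+2v\tau/3))$. Our operator is such a sum, with one term for each triple and $v=1/(n^2p)$. Take $\tau=3\sqrt{v\log n}$.
\end{proof}

\begin{lemma}\label{quad}
Let $A=A_{c,l}$ for a corner $c=(\alpha,\beta)$ of some $P_i$ or $Q_i$. Uniformly in $a\neq a'$ and $b\neq b'$,
\begin{enumerate}
\item $\EI A(a,b)^2=O(n^{6\e})$;
\item $\EI A(a,b)A(a,b')$ and $\EI A(a,b)A(a',b)$ are $1+o(1)$;
\item $\EI|\Xi(b,b')|=o(1)$, where $\Xi(b,b')=\av_a\,(A(a,b)-1)(A(a,b')-1)$.
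\end{enumerate}
\end{lemma}

\begin{proof}
Consider a product of at most four entries $A(a_j,b_j)$. Let $\lambda_j$ be independent uniform labellings with $\lambda_j(\alpha)=a_j$ and $\lambda_j(\beta)=b_j$. Let $\Phi_j$ be the set of faces $f$ such that $\lambda_j(f)=\lambda_h(f)$ for some $h<j$. Distinct faces use independent sets $R_{l,f}$, so the expectation of the product is the mean of $\prod_jp^{-|\Phi_j|}$. We reveal the labellings one at a time.

Let $\Phi$ be a nonempty set of faces of the disc. Write $\partial$ for the number of edges lying in exactly one face of $\Phi$, and $\kappa$ for the number of edges among $\alpha,\beta$ which lie in a face of $\Phi$. The faces of $\Phi$ have $(3|\Phi|+\partial)/2$ edges in all. If $\Phi_j=\Phi$, then $\lambda_j$ repeats an earlier label on each of them, and all but $\kappa$ of these labels are random. So, given the earlier labellings, the event $\Phi_j=\Phi$ contributes
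\begin{equation}\label{e3}
O\big(p^{-|\Phi|}n^{\kappa-(3|\Phi|+\partial)/2}\big)=O\big(n^{\kappa-\partial/2+\e|\Phi|}\big)
\end{equation}
to the mean of $p^{-|\Phi_j|}$.

If $|\Phi|=1$, then $\partial=3$ and $\kappa\leq1$. If $2\leq|\Phi|\leq6$, then $\partial\geq4$, as one sees on the dual graph of the octahedron, which is a cube. Put $\delta=n^{-1/2+\e}$. By \eqref{e2}, the quantity \eqref{e3} is $O(\delta)$ when $\kappa\leq1$, and $O(n^{6\e})$ when $\kappa=2$. The case $\kappa=2$ can only occur if $a_j$ is one of the earlier $a_h$ and $b_j$ is one of the earlier $b_h$. Thus the conditional mean of $p^{-|\Phi_j|}$ is always $O(n^{6\e})$, and it is $1+O(\delta)$ if $a_j$ or $b_j$ is new. This proves (1) and (2), and also
\begin{equation}\label{e4}
\EI A(a,b)^2A(a,b')^2=O(n^{12\e})=o(n).
\end{equation}

Next we claim that
\begin{equation}\label{e5}
\EI A(a,b)A(a,b')A(a',b)A(a',b')=1+o(1).
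\end{equation}
Reveal the labellings in this order. Let $\Omega$ be the event that no two of $\lambda_1,\lambda_2,\lambda_3$ agree on an edge other than $\alpha,\beta$. It has probability $1-O(1/n)$. The product of the first three factors $p^{-|\Phi_j|}$ equals 1 on $\Omega$ and has mean $1+O(\delta)$. Hence the complement of $\Omega$ contributes $O(\delta n^{6\e})=o(1)$ to \eqref{e5}.

On $\Omega$, two faces of $\Phi_4$ with a common edge must take their labels from the same $\lambda_h$. The face containing $\alpha$ can only take them from $\lambda_3$, and the face containing $\beta$ only from $\lambda_2$. So if $\kappa=2$, the set $\Phi_4$ is disconnected in the dual graph. Then $\partial\geq6$, and \eqref{e3} is $O(n^{-1+6\e})$. Thus on $\Omega$ the last factor has conditional mean $1+o(1)$, which proves \eqref{e5}.

By (1), (2), \eqref{e4} and \eqref{e5}, the variables $\av_aA(a,b)$ and $\av_aA(a,b)A(a,b')$ have mean $1+o(1)$ and variance $o(1)$. Expanding $\Xi$ gives (3).
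\end{proof}

We now remove the kernels from a product one at a time by the Cauchy--Schwarz inequality, as is usual for sparse pseudorandom weights (compare \cite{CFZ}).

\begin{lemma}\label{comp}
For each fixed $\eta>0$, the kernels $B_1,B_2,B_3$ are $(D,\eta)$-compatible with high probability.
\end{lemma}

\begin{proof}
Let $c_0,\ldots,c_D$ be corners whose second edges have the same type, and of which only $c_0$ may be a corner of $T$. The kernels $A_l=A_{c_l,l}$ are independent. We first show that for each $j$,
\begin{equation}\label{e6}
\sup_{\|F\|_\infty\leq1}\ \av_{\bf a}\Big|\av_bF(a_j,b)A_j(a_j,b)\Big(\prod_{l\neq j}A_l(a_l,b)-1\Big)\Big|\longrightarrow0
\end{equation}
in probability. By telescoping, the inner average is the sum over $l\neq j$ of
\[
\Delta_l({\bf a})=\av_b\,(A_l(a_l,b)-1)F(a_j,b)W_l({\bf a},b),\qquad W_l({\bf a},b)=\prod_{h>l\text{ or }h=j}A_h(a_h,b).
\]
The product $W_l$ has at most $D$ factors, and involves neither $A_l$ nor $a_l$. It suffices to bound $\av_{\bf a}\Delta_l^2$ by a quantity which does not depend on $F$ and tends to 0 in probability.

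Suppose first that $l=0$ and that $c_0$ is a corner of $T$. Averaging over $a_0$ and using Lemma \ref{tri}, we get with high probability
\[
\av_{\bf a}\Delta_0^2\leq O(n^{-1/2+\e}\log n)\av_{{\bf a},b}W_0^2 .
\]
The last average has expectation $O(n^{6D\e})$ by Lemma \ref{quad}, and we conclude by \eqref{e2} and Markov's inequality.

In all other cases, expanding the square and averaging over $a_l$ gives
\[
\av_{\bf a}\Delta_l^2\leq\av_{{\bf a},b,b'}|\Xi_l(b,b')|\,W_l({\bf a},b)W_l({\bf a},b'),
\]
where $\Xi_l$ is associated to $A_l$ as in Lemma \ref{quad}. The expectation of each term factors, by independence. For $b\neq b'$ it is $o(1)$, by Lemmas \ref{tri} and \ref{quad}. For $b=b'$ it is bounded by a product of at most $D+1$ second moments. One of these is $O(n^{1/2+\e})$ and the others are $O(n^{6\e})$. Since $b=b'$ has probability $1/n$, these terms contribute $O(n^{-1/2+(6D+1)\e})=o(1)$. This proves \eqref{e6}.

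Now fix $i$. Separate the blocks and expand the averages which define the $B_{i,l}$. There are only finitely many choices of corners, so \eqref{e6} also holds on $V_i$, with $B_{i,l}$ in place of $A_l$. For ${\bf a}\in V_i^{D+1}$ put
\[
w_{\bf a}(b)=\frac1{D+1}\sum_{h=0}^D\ \prod_{l=0}^DB_{i,l}(a_{l+h},b),
\]
where the indices of ${\bf a}$ are read modulo $D+1$. As $h$ varies, $a_j$ is paired once with each $B_{i,l}$. Hence for each $j$,
\begin{equation}\label{e7}
\sup_{\|F\|_\infty\leq1}\ \av_{\bf a}\Big|\av_b\big(w_{\bf a}(b)-B_i(a_j,b)\big)F(a_j,b)\Big|\longrightarrow0
\end{equation}
in probability.

It remains to normalize. Let $Z_{\bf a}=\av_bw_{\bf a}(b)$. By Lemmas \ref{tri} and \ref{quad}, the row averages $\av_bA(a,b)$ of all the corner kernels used in $B_i$ have mean 1 and variance $o(1)$. Together with \eqref{e7} for $F=1$, this shows that $\av_{\bf a}|Z_{\bf a}-1|\to0$ in probability. Let $\nu_{\bf a}$ be the probability measure proportional to $w_{\bf a}$, or any probability measure if $Z_{\bf a}=0$. Then $\int F(a_j,b)\,d\nu_{\bf a}(b)$ and $\av_bw_{\bf a}(b)F(a_j,b)$ differ by at most $|Z_{\bf a}-1|\,\|F\|_\infty$, and the lemma follows from \eqref{e7}.
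\end{proof}

\subsection{Decreasing the energy}\label{53}
Proposition \ref{p7} involves the largest displacement, so we compare it with the energy.

\begin{lemma}\label{sup}
Assume the conclusions of Lemma \ref{tri} for the six corners of $T$. If $n$ is large, then for every $R$-action and all $x_1,x_2,x_3$ we have $\max\rho\leq300\sqrt\En$.
\end{lemma}

\begin{proof}
For $g:S\to\RI$ put $\|g\|^2=\frac1n\sum g(a)^2$ and
\[
Lg(a)=\frac1{n^2p}\sum\big(g(b)+g(c)\big).
\]
The sum is over the triples of $R_{0,T}$ containing $a$, and $b,c$ are their other two entries. For such a triple $\rho(a)\leq\rho(b)+\rho(c)$. Since $\deg\geq1/2$, we get $\rho\leq2L\rho$, and therefore $\rho\leq8L^3\rho$.

The six nonzero blocks of $L$ are given by the corner kernels of $T$. Let $J$ be the operator obtained by replacing these kernels by 1, and let $U=L-J$. For large $n$, Lemma \ref{tri} and \eqref{e2} give $\|Ug\|\leq n^{-1/5}\|g\|$. Moreover
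\[
\|Lg\|_\infty\leq4\|g\|_\infty,\qquad\|Jg\|_\infty\leq2\|g\|,\qquad\|g\|_\infty\leq\sqrt n\,\|g\|.
\]
From $L^3=L^2J+LJU+JU^2+U^3$ we obtain $\|L^3\rho\|_\infty\leq(32+o(1))\|\rho\|$. As $\|\rho\|^2=\En$, the lemma follows.
\end{proof}

We can now prove Theorem \ref{th3}. Put
\[
C=300^2,\qquad t=\frac1{24C(D+1)} .
\]
Choose $k\geq D+1$ and then $\eta>0$ so that $2k^{D+1}\eta+8/k\leq t^2/2$. These constants depend only on $D$. With high probability the conclusions of Lemmas \ref{tri}, \ref{comp} and \ref{sup} hold, and we assume that they do.

Consider an $R$-action on a complete CAT(0) space $X$ of dimension at most $D$, and a triple $(x_1,x_2,x_3)$ of energy $\En$. Let $M=\sqrt{C\En}$. By Lemma \ref{sup}, each $z_i$ takes values in the ball of radius $M$ about $x_i$. By Lemma \ref{pos} there is an index $i$ such that
\[
\av_{a,b\in V_i}B_i(a,b)\langle z_i(a),z_i(b)\rangle_{x_i}\geq\frac{\En}{24(D+1)}=tM^2 .
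\]
Let $x_i'$ be the barycenter of the points $z_i(a)$, $a\in V_i$. Then $\dist(x_i,x_i')\leq M$, and Proposition \ref{p7} gives
\[
\av_{a\in V_i}\dist(x_i',z_i(a))^2\leq\av_{a\in V_i}\dist(x_i,z_i(a))^2-\frac{t^2M^2}2 .
\]
The map $z_i$ does not depend on $x_i$, and the terms of $\En$ which involve $x_i$ add up to twice the average on the right. So replacing $x_i$ by $x_i'$ produces a triple of energy at most $(1-Ct^2)\En$.

Repeat this operation. The energies decrease geometrically, and each step moves one point by at most $300$ times the square root of the current energy. Since $X$ is complete, the triples converge to a triple of energy zero. This is the assertion of Theorem \ref{th3}. \qed

\section{More on fixed points}

A fixed point theorem for trees forbids splittings as a graph of groups. Theorem \ref{th1} has the corresponding consequence in higher dimension.

\begin{corollary}
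Let $D$, $d$ and $G$ be as in Theorem \ref{th1}. With high probability the following holds. If $H$ is the fundamental group of a nonpositively curved complex of groups over a finite piecewise Euclidean complex of dimension at most $D$, then the image of every homomorphism $G\to H$ lies in a conjugate of a local group.
\end{corollary}

Indeed, such a complex of groups is developable. The group $H$ acts on a complete CAT(0) complex of the same dimension, and the stabilizers of points are conjugates of local groups \cite[Chapter III.$\mathcal C$]{BH}.

\begin{remark}
The dimension enters the proof only through the Helly property for balls, so Theorem \ref{th1} holds for all complete CAT(0) spaces in which balls have Helly number at most $D+1$. The Helly property alone would not suffice. By Lang \cite{La}, a hyperbolic group acts geometrically on its injective hull, where any family of pairwise intersecting closed balls has a common point.
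\end{remark}

Some lower bound on the density is necessary in Theorem \ref{th1} when $D\geq2$, in view of \cite{Brown}. We do not claim that our bound is optimal. The main remaining question is whether a random group at a fixed density close to $1/2$ acts geometrically on any CAT(0) space, and if so whether a dimension of the order of $1/(1-2d)$ is enough.

\end{document}
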